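\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\leps}{\lvert\log\eps\rvert}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\title[Stability and quantization for Ginzburg--Landau vortices]{Stability and quantization of energy for higher-dimensional Ginzburg--Landau vortices}
\author{Claude}
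\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the second variation of the complex Ginzburg--Landau energy, at any entire solution and in any dimension, is dominated by the square of a Dirac-type operator, with an explicit nonnegative remainder. Combining this identity with an index theorem, we prove that a stable solution on $\R^{n-2}\times\R^2$ whose modulus tends to one at a polynomial rate away from $\R^{n-2}\times\{0\}$ has degree $0$ or $\pm1$. No symmetry, periodicity or energy bound is assumed. This was known for $n=2$, by a computer-assisted argument. We then address the question of Pigati and Stern, whether a Morse index bound restores the quantization of energy. In every dimension, we give a positive answer when the vortices lie along a positively oriented multivalued graph of small slope, which is allowed to branch. This class contains non-quantized examples when the index is not bounded. The question without a graphical hypothesis is not settled here.
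\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Ginzburg--Landau equations and the stability question}
We study solutions $u:\Omega\subseteq\R^n\to\C\cong\R^2$ of
\begin{equation}\label{gl}
\eps^2\Delta u=-(1-|u|^2)u,
\end{equation}
the critical points of $E_\eps(u)=\int e_\eps(u)$, where $e_\eps(u)=\frac12|\nabla u|^2+\frac{(1-|u|^2)^2}{4\eps^2}$. The second variation at $u$ is
$$Q(V)=\int\Big(|\nabla V|^2-\frac{1-|u|^2}{\eps^2}|V|^2+\frac{2}{\eps^2}|u\cdot V|^2\Big).$$
The \emph{Morse index} of $u$ is the maximal dimension of a space of compactly supported fields on which $Q$ is negative definite, and $u$ is \emph{stable} if its index is zero.

When $E_\eps(u_\eps)=O(\leps)$, the concentrated part of the limit of the measures $\frac{e_\eps(u_\eps)}{\pi\leps}\,dx$ is the weight of a stationary rectifiable $(n-2)$-varifold \cite{BBO}. For minimizers this varifold is integral \cite{LR}. Pigati and Stern \cite{PS} showed that for general solutions with $n\ge3$ the possible densities are exactly $\{1\}\cup[2,\infty)$. Their non-integer examples are rescalings of the helical solutions of D\'avila, del Pino, Medina and Rodiac \cite{DDMR}. They noted that these appear to be unstable, and raised the following question, which is relevant to min-max constructions such as \cite{St}.

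\begin{question}\label{q}
Is the limit density an integer if the solutions are stable, or have bounded Morse index?
\end{question}

For the scalar Allen--Cahn equation, stability is exploited through the Sternberg--Zumbrun inequality \cite{SZ}, which underlies the sheet separation estimates of Wang and Wei \cite{WW}. That inequality comes from the test function $|\nabla u|$, and has no direct analogue for systems. For the self-dual abelian Higgs equations, a substitute was found by Badran \cite{Ba} and used by Badran, Guaraco and Halavati \cite{BGH}, in dimensions three and four.

For \eqref{gl} in the plane, the radial vortices of degree $|d|\ge2$ are unstable \cite{OS}. Liu and Zhao \cite{LZ} recently proved that every nonconstant stable solution on $\R^2$ with $|u|\to1$ at infinity is the radial vortex of degree $\pm1$. Their proof uses two-dimensional identities and inequalities for the vortex profile which are verified by computer. In higher dimensions there is an additional difficulty: a cluster of vortices can oscillate, cross itself or branch in the remaining $n-2$ variables, and no description of such solutions is available.

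\subsection{Instability and quantization results}
Throughout, $m:=n-2$, points are written as $x=(y,z)\in\R^m\times\R^2$, and $P:=\R^m\times\{0\}$. We set $\ang z:=1+|z|$.

\begin{definition}
A \emph{filament} is a solution $u:\R^n\to\C$ of \eqref{gl} with $\eps=1$ such that
$$1-|u(y,z)|^2\le C\ang z^{-a}$$
for some $a,C>0$. Its \emph{degree} is the degree of $u(y,\cdot)$ on large circles.
\end{definition}

The zero set of a filament lies in a cylinder, inside which it may be arbitrarily complicated. Our first main result shows that no internal structure can stabilize a multiple vortex.

\begin{theorem}\label{main1}
For every $n\ge2$, a filament of degree $|d|\ge2$ is unstable. If $n\ge3$, its Morse index in $B_R(0)$ is at least $cR^{n-2}$ for large $R$, with $c=c(u)>0$.
\end{theorem}

The energy of a filament in $B_R$ is $(\pi\omega_md^2+o(1))R^m\log R$, where $\omega_m$ is the volume of the unit ball of $\R^m$; see Lemma \ref{decay}. When $d=0$, this forces $u$ to be constant, by \cite[Corollary 1.9]{PS}. We therefore get the following.

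\begin{corollary}\label{cor}
A nonconstant filament which is stable, or has finite Morse index and $n\ge3$, has degree $\pm1$ and satisfies
$$\lim_{R\to\infty}\frac{E_1(u;B_R)}{\pi\omega_{n-2}R^{n-2}\log R}=1.$$
\end{corollary}

When $n=2$, every solution with $|u|\to1$ at infinity is a filament \cite{CWYY,LYYYZ,Sh}, and those of degree $\pm1$ are radial \cite{Mir}. Hence we also obtain a proof of the theorem of Liu and Zhao which uses neither the vortex profile nor a computer.

Our second main result concerns Question \ref{q}. We use Almgren's $N$-valued Lipschitz maps, as presented in \cite{DS}.

\begin{theorem}\label{main2}
Let $n\ge3$, and let $u_\eps:B_2^n\to\C$ be solutions of \eqref{gl} with uniformly bounded Morse index, such that
$$\frac{e_\eps(u_\eps)}{\pi\leps}\,dx\rightharpoonup\theta\,\mathcal H^{n-2}|_P\qquad\text{as }\eps\to0.$$
Suppose that there are $a,\Lambda>0$ and $N$-valued maps $f_\eps$ from $B_2^m$ to $\R^2$, with graphs $\Sigma_\eps$ and with $\sup|f_\eps|+\operatorname{Lip}(f_\eps)\to0$, such that:
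\begin{enumerate}
\item $1-|u_\eps(x)|^2\le\big(\Lambda\eps/\dist(x,\Sigma_\eps)\big)^a$;
\item on every circle in a slice $\{y\}\times\R^2$ at distance more than $\Lambda\eps$ from $\Sigma_\eps$, the degree of $u_\eps$ is the number of enclosed values of $f_\eps(y)$, counted with multiplicity.
\end{enumerate}
Then $\theta=N$. Moreover, if the $u_\eps$ are stable and $N\ge2$, the least distance $r_\eps(y)$ between two of the $N$ values of $f_\eps(y)$ satisfies
\begin{equation}\label{sep}
\inf_{B^m_{3/2}}\frac{r_\eps}{\eps}\to\infty,\qquad\int_{B^m_{1/2}}\frac{dy}{r_\eps^2}\le C\leps^2.
\end{equation}
\end{theorem}

The sheets of $\Sigma_\eps$ are allowed to coincide, cross or branch. That they do not is part of the conclusion. The index bound cannot be dropped: by the estimates in \cite[Section 6]{PS}, the two-helix examples given there satisfy (1) and (2) with $N=2$, and their densities fill the interval $[2,3)$.

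These results fall short of a complete answer to Question \ref{q}. Theorem \ref{main2} does not cover vortex sets with steep portions or with sheets of opposite orientations, and we work with the Euclidean metric. We also do not prove that a stable filament of degree one is independent of $y$ when $n\ge3$.

\subsection{Proof ideas}
Set $\eps=1$ and $h=1-|u|^2$, and let $D$ be the Euclidean Dirac operator. We test stability with spinor-valued variations $V$, coupled to an auxiliary spinor $\xi=h\psi$. The key identity, in its simplest form, is
\begin{equation}\label{intro.id}
\int|DV-u\xi|^2+\tfrac12|D\xi-2u\cdot V|^2=Q(V)+\int h|V+(Du)\psi|^2+\tfrac12h^2|\nabla\psi|^2.
\end{equation}
Thus, if $u$ is stable, any decaying solution of the first-order system $DV=u\xi$, $D\xi=2u\cdot V$ has constant $\psi$, and $V$ is an infinitesimal translation of $u$. To prove instability it suffices to produce more solutions than the translations account for.

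This system does not change when $u$ is conjugated, so its index cannot detect the degree. However, \eqref{intro.id} belongs to a one-parameter family of identities, obtained by mixing translations with phase rotations. After adding a small confining term, the corresponding operators have spectral flow $\pm2d$, by the Callias index theorem. We then show that, for a stable filament, every zero mode is close to a translation with a Gaussian profile in $y$. At most two such modes can occur, so $|d|\le1$.

For Theorem \ref{main2}, a blow-up and Theorem \ref{main1} show that the sheets never come within $O(\eps)$ of each other. A second identity then shows that translating one sheet, with a suitable correction of the phase, is an almost null direction for $Q$. By stability it must be an approximate Jacobi field. This fails near any other sheet that comes too close, and \eqref{sep} follows.

Several of these ideas have antecedents. Solving a first-order equation to obtain test fields recalls Micallef's work on stable minimal surfaces \cite{Mic}. Dirac operators with a vortex as mass term go back to Jackiw and Rossi \cite{JR}. Twisting a Dirac operator to create small eigenvalues is due to Gromov--Lawson \cite{GL} and Vafa--Witten \cite{VW}. The scheme of deducing sheet separation from stability is that of \cite{WW}. We have not found the identities of Section \ref{sec.prelim} in the literature.

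\section{Preliminary estimates and identities}\label{sec.prelim}

\subsection{Notation and pointwise bounds}
Let $J$ be the rotation of $\R^2$ by $\pi/2$, and set
$$j:=Ju\cdot du,\qquad\omega:=dj=2\,du^1\wedge du^2.$$
By \eqref{gl}, $\dive j=0$. We write $X\lesssim Y$ if $X\le CY$ with $C$ independent of the parameters $\eps,\lambda,c$ appearing below, and $\|\cdot\|$ is the $L^2$ norm.

Entire solutions with $\eps=1$ satisfy $|u|\le1$ and $|\nabla u|^2\le h:=1-|u|^2$ \cite{Sm}, as well as
\begin{equation}\label{h.eq}
-\tfrac12\Delta h+|u|^2h=|\nabla u|^2.
\end{equation}
Hence $|\Delta h|\le2h$. For nonconstant $u$, the Harnack inequality gives $h>0$ and $|\nabla h|\lesssim h$.

For the solutions of Theorem \ref{main2}, \cite[Proposition A.2]{PS} gives $|u|\le1+C\eps^2$ and, for a suitable constant $C_0$,
$$h_\eps:=\frac{1-|u|^2}{\eps^2}+C_0\ge|\nabla u|^2+1$$
in the interior. As before, $|\nabla h_\eps|\lesssim h_\eps/\eps$. For entire solutions we put $h_\eps:=h$.

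Fix a smooth function $g$ with $g(s)=1/s$ for $s\ge\frac14$, and set
$$F:=(g(|u|^2)-1)j,\qquad\tilde\omega:=d(j+F)=\omega+dF.$$
Then $\tilde\omega$ is supported in $\{|u|\le\frac12\}$. The preceding bounds and elliptic estimates at scale $\eps$ give
\begin{equation}\label{F.bd}
|\tilde\omega|\lesssim\eps^{-2},\qquad|F|+\eps|\nabla F|\lesssim\eps^2h_\eps^{3/2},\qquad|\nabla u|^2-|j|^2\lesssim\eps^2h_\eps^2.
\end{equation}
The next lemma is proved in the appendix. Here $\vartheta$ is the polar angle of $z$.

\begin{lemma}\label{decay}
(i) A filament of degree $d$ satisfies $h\lesssim\ang z^{-2}$ and, uniformly in $y$ as $|z|\to\infty$,
\begin{equation}\label{asym}
j=d\,\nabla\vartheta+o(|z|^{-1}),\qquad\nabla u=d\,Ju\otimes\nabla\vartheta+o(|z|^{-1}).
\end{equation}
If $d\ne0$, then $\inf_{|z|\le R}h>0$ for every $R$.

(ii) In the setting of Theorem \ref{main2}, $h_\eps\lesssim(\eps+\dist(x,\Sigma_\eps))^{-2}+\leps$ on $B_{7/4}$.
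\end{lemma}

\subsection{A Dirac operator for the second variation}
Let $u$ be a nonconstant entire solution with $\eps=1$. Let $S=\C^{2^{m+1}}$ carry $2m+3$ anticommuting Hermitian involutions
$$\gamma_0,\gamma_1,\dots,\gamma_n,\gamma_1',\dots,\gamma_m',$$
and put $D:=\sum_{k=1}^n\gamma_k\de_k$. We consider maps $\Psi=(V,\zeta)$ with $V\in\R^2\otimes S$ and $\zeta\in S$. We extend $Q$ to such $V$ by summing over the real and imaginary parts of the components in $S$. Stability still gives $Q(V)\ge0$.

For $c\in\R$, define a real skew-symmetric $3\times3$ matrix and a skew-adjoint operator by
$$M_c(V,\zeta):=\big(cJV-\sqrt2\,u\zeta,\ \sqrt2\,u\cdot V\big),\qquad\cD_c:=D+\gamma_0M_c.$$
For $s\in S$, set
$$H:=h+c^2,\qquad Z_cs:=\sum_k\de_ku\otimes\gamma_ks+c\,Ju\otimes\gamma_0s,\qquad\cS_cs:=\Big(-Z_cs,\ \frac{H}{\sqrt2}\gamma_0s\Big).$$
The Clifford relations give $|Z_cs|^2=(|\nabla u|^2+c^2|u|^2)|s|^2$.

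\begin{proposition}\label{identity}
For constant $s$ we have $\cD_c\cS_cs=0$. For compactly supported $\Psi=(V,\zeta)$, with $\psi:=\sqrt2\,\gamma_0\zeta/H$,
\begin{equation}\label{id}
\|\cD_c\Psi\|^2=Q(V)+\int H|V+Z_c\psi|^2+\tfrac12H^2|\nabla\psi|^2.
\end{equation}
\end{proposition}

\begin{proof}
Let $\xi:=H\psi$ and $T:=D+c\gamma_0J$. Then $T$ is skew-adjoint, $T^2=\Delta-c^2$, and
$$\cD_c\Psi=\Big(TV-u\xi,\ -\frac{\gamma_0}{\sqrt2}(D\xi-2u\cdot V)\Big).$$
For constant $s$ we have $Z_cs=T(us)$. Hence $-TZ_cs=(c^2u-\Delta u)s=Hus$, and $-2u\cdot Z_cs=D(Hs)$. This is the first claim.

For the second, expand the two squares:
\begin{align*}
\|TV-u\xi\|^2&=\int|\nabla V|^2+c^2|V|^2+|u|^2|\xi|^2-2\operatorname{Re}\ang{\xi,\,u\cdot DV-c\gamma_0Ju\cdot V},\\
\tfrac12\|D\xi-2u\cdot V\|^2&=\int\tfrac12|\nabla\xi|^2+2|u\cdot V|^2+2\operatorname{Re}\ang{\xi,\,u\cdot DV+\textstyle\sum_k\gamma_k\de_ku\cdot V}.
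\end{align*}
The terms containing $u\cdot DV$ cancel, so
$$\|\cD_c\Psi\|^2=Q(V)+\int H|V|^2+2\operatorname{Re}\ang{Z_c\xi,V}+\tfrac12|\nabla\xi|^2+|u|^2|\xi|^2.$$
By \eqref{h.eq}, $-\frac12\Delta H+|u|^2H=|\nabla u|^2+c^2|u|^2$. Substituting $\xi=H\psi$ and integrating by parts,
$$\int\tfrac12|\nabla\xi|^2+|u|^2|\xi|^2=\int\tfrac12H^2|\nabla\psi|^2+H|Z_c\psi|^2.$$
Completing the square gives \eqref{id}.
\end{proof}

If $u$ is stable, approximation and Fatou's lemma give, for every $\Psi\in H^1(\R^n)$,
\begin{equation}\label{stab}
\int H|V+Z_c\psi|^2+\tfrac12H^2|\nabla\psi|^2\le\|\cD_c\Psi\|^2.
\end{equation}

\subsection{Translating part of the vortex set}
The second identity holds for local solutions and any $\eps$. We also write $Q$ for the associated bilinear form, and we identify vector fields with one-forms.

\begin{proposition}\label{identity2}
Let $\chi$ be a Lipschitz function and $\alpha$ an $H^1$ vector field, both compactly supported. For $e\in\R^n$, set $V^e:=\chi\,\de_eu+\alpha_e\,Ju$. Summing over an orthonormal basis,
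\begin{equation}\label{id2}
\begin{split}
\sum_eQ(V^e)=\int{}&|d\alpha+d\chi\wedge j|^2+|\dive\alpha+j\cdot\nabla\chi|^2\\
&+(|\nabla u|^2-|j|^2)|\nabla\chi|^2-(1-|u|^2)|\nabla\alpha|^2.
\end{split}
\end{equation}
Moreover, if $X$ is a test function and $\varphi$ is harmonic near its support, then
\begin{equation}\label{pairing}
Q(X\de_eu,\varphi Ju)=\int X\sum_k\omega_{ek}\,\de_k\varphi.
\end{equation}
\end{proposition}

\begin{proof}
Both $\de_eu$ and $Ju$ solve the linearized equation. Therefore
$$Q(\chi\de_eu)=\int|\nabla\chi|^2|\de_eu|^2,\qquad Q(\varphi Ju)=\int|u|^2|\nabla\varphi|^2.$$
We have $\de_eu\cdot Ju=j_e$ and $\de_eu\cdot J\de_ku-\de_k\de_eu\cdot Ju=-\de_ej_k$. Subtracting $Q(\de_eu,\chi\varphi Ju)=0$ thus gives
$$Q(\chi\de_eu,\varphi Ju)=\int j_e\nabla\chi\cdot\nabla\varphi-\varphi\sum_k\de_k\chi\,\de_ej_k.$$
If $\varphi$ is harmonic, integrating by parts with $\dive j=0$ gives \eqref{pairing}. If $\varphi=\alpha_e$, summing over $e$ and integrating by parts twice gives
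$$\sum_eQ(\chi\de_eu,\alpha_eJu)=\int\ang{d\chi\wedge j,d\alpha}+(j\cdot\nabla\chi)\dive\alpha.$$
Now \eqref{id2} follows from $\int|\nabla\alpha|^2=\int|d\alpha|^2+|\dive\alpha|^2$ and $|d\chi\wedge j|^2+|j\cdot\nabla\chi|^2=|j|^2|\nabla\chi|^2$.
\end{proof}

\section{The twisted operator and its spectral flow}

In this section $u$ is a filament of degree $d\ne0$, not necessarily stable. For small $\lambda>0$, set
$$B:=\lambda^2\sum_{k=1}^my_k\gamma_k',\qquad A_c:=-i\cD_c+B+\lambda\gamma_0.$$
Split $D=D_y+D_z$, and write
$$A_y:=-iD_y+B,\qquad A^\flat:=A_y-iD_z+\lambda\gamma_0.$$
The three summands of $A^\flat$ anticommute. The operator $A_c=A^\flat-i\gamma_0M_c$ is a bounded perturbation of $A^\flat$, and both are self-adjoint on the domain $\{\Psi\in H^1:|y|\Psi\in L^2\}$.

The square of $A_y$ is a harmonic oscillator,
$$A_y^2=-\Delta_y+\lambda^4|y|^2-\lambda^2\sum_{k=1}^mi\gamma_k\gamma_k',$$
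with spectrum in $2\lambda^2\{0,1,2,\dots\}$. In particular
\begin{equation}\label{osc}
\|\nabla_y\beta\|^2+\|B\beta\|^2\le\|A_y\beta\|^2+m\lambda^2\|\beta\|^2.
\end{equation}
The kernel of $A_y$ in $L^2(\R^m;S)$ is $e^{-\lambda^2|y|^2/2}S_0$, where $S_0$ is the two-dimensional subspace on which all $i\gamma_k\gamma_k'$ equal $1$. On $S_0$ the matrices $\gamma_0,\gamma_{n-1},\gamma_n$ act as Pauli matrices. Hence the Hermitian involution
$$\Gamma:=i\gamma_0\gamma_{n-1}\gamma_n$$
is a scalar $\pm1$ on $S_0$. It anticommutes with $A_y$ and commutes with $\gamma_0$. When $m=0$, we have $A_y=0$ and $S_0=S$.

Since $B$ anticommutes with $A_c-B$ up to a term of norm at most $m\lambda^2$,
\begin{equation}\label{B.bd}
\|(A_c-B)\Psi\|^2+\|B\Psi\|^2\le\|A_c\Psi\|^2+m\lambda^2\|\Psi\|^2.
\end{equation}

\begin{lemma}\label{ext}
There is $R_0$, independent of $\lambda$ and $c$, such that every $\Psi=(V,\zeta)$ in the domain which is supported in $\{|z|\ge R_0\}$ satisfies
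\begin{equation}\label{ext1}
\||z|^{-1/4}\Psi\|+\||z|^{3/4}u\cdot V\|\lesssim\||z|^{3/4}A_c\Psi\|.
\end{equation}
If in addition $A_c\Psi$ is supported in $\{|z|\le2R_0\}$, then for $1\le s\le1/\lambda$
\begin{equation}\label{ext2}
\int_{|z|\ge s}|\Psi|^2\lesssim\log\frac{2}{\lambda s}\,\|A_c\Psi\|^2.
\end{equation}
\end{lemma}

\begin{proof}
Take $R_0$ so large that $|u|^2\ge\frac34$ for $|z|\ge R_0$. There, $\ker M_c$ is spanned by the unit vector $\nu$ proportional to $(Ju,-c/\sqrt2)$, and $|\nabla\nu|\lesssim|z|^{-1}$. The other eigenvalues of $M_c$ are $\pm i\sqrt{c^2+2|u|^2}$.

Write $\Psi=\nu\phi+\Psi^\perp$ with $\phi=\nu\cdot\Psi$, and note that $|u\cdot V|\le|\Psi^\perp|$. Since $\de_k\nu\perp\nu$,
\begin{equation}\label{split}
A^\flat\phi=\nu\cdot A_c\Psi-i\sum_k\gamma_k\,\de_k\nu\cdot\Psi^\perp,\qquad|A_c\Psi^\perp|\lesssim|A_c\Psi|+|\nabla\nu||\Psi|.
\end{equation}
The anticommutator of $A_y-iD_z$ and $\gamma_0(\lambda-iM_c)$ is a matrix of size $O(|\nabla u|)$. Hence, for $R_0$ large, $\|A_cY\|\ge\frac12\|Y\|$ whenever $Y\perp\nu$ is supported in $\{|z|\ge R_0\}$. We apply this to $Y=\min\{|z|,\tau\}^p\Psi^\perp$ with $|p|\le1$, absorb the derivative of the weight, and let $\tau\to\infty$. This gives
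\begin{equation}\label{perp}
\||z|^p\Psi^\perp\|\lesssim\||z|^pA_c\Psi\|+\||z|^{p-1}\Psi\|.
\end{equation}

Next, $(A^\flat)^2=\mu^2-\Delta_z$ with $\mu:=(A_y^2+\lambda^2)^{1/2}\ge\lambda$. So $(A^\flat)^{-1}$ is convolution in $z$ with the kernel $\frac1{2\pi}A^\flat K_0(\mu|z|)$, where $K_0$ is the modified Bessel function. As an operator on $L^2(\R^m;S)$, this kernel has norm at most
\begin{equation}\label{kernel}
C|z|^{-1}e^{-\lambda|z|/2}.
\end{equation}
The Stein--Weiss inequality \cite{SW} states that convolution with $|z|^{-1}$ on $\R^2$ is bounded from $L^2(|z|^{3/2}dz)$ to $L^2(|z|^{-1/2}dz)$. Together with \eqref{split} and \eqref{perp}, it gives
$$\||z|^{-1/4}\Psi\|\lesssim\||z|^{3/4}A_c\Psi\|+\||z|^{-5/4}\Psi\|.$$
The last term is absorbed for $R_0$ large. Using \eqref{perp} with $p=\frac34$, we obtain \eqref{ext1}.

For \eqref{ext2}, normalize $\|A_c\Psi\|=1$. Then $\||z|^{3/4}\Psi^\perp\|\lesssim1$, and $f:=A^\flat\phi$ satisfies $\||z|^{7/4}f\|\lesssim1$. Let $f_\tau$ be the part of $f$ in the dyadic shell $\tau\le|z|<2\tau$. We use \eqref{kernel}, with Young's inequality on $\{|z|\le4\tau\}$ and Minkowski's inequality outside. The $L^2$ norm of $(A^\flat)^{-1}f_\tau$ on $\{|z|\ge s\}$ is then at most
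$$C\tau\Big(\log\frac2{\lambda s}\Big)^{1/2}\|f_\tau\|\lesssim\tau^{-3/4}\Big(\log\frac2{\lambda s}\Big)^{1/2}.$$
Summing over $\tau$ completes the proof.
\end{proof}

We will use the Callias index theorem \cite{Ca}, in the form given in \cite{An}. Let $\Phi$ be a Hermitian matrix field on $\R^3$ such that $\Phi^2-C|\nabla\Phi|$ is uniformly positive outside a compact set, for a suitable constant $C$. Then the Dirac operator of $\R^3$ with mass term $\Phi$ is Fredholm. Up to a universal sign, its index is the first Chern number of the negative eigenbundle of $\Phi$ over a large sphere.

\begin{proposition}\label{flow}
For every small $\lambda>0$ we have $\sum_{c\in\R}\dim\ker A_c\ge2|d|$.
\end{proposition}

\begin{proof}
By \eqref{B.bd}, $A_c$ is coercive on functions supported where $|y|$ is large. By \eqref{split}, \eqref{perp} with $p=0$, and $\|A^\flat\phi\|\ge\lambda\|\phi\|$, it is also coercive on functions supported where $|z|$ is large, depending on $\lambda$. Thus $A_c$ is Fredholm.

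When $|c|$ is large, $\nu$ is defined on all of $\R^n$, with $|\nabla\nu|\lesssim1/|c|$, and the nonzero eigenvalues of $M_c$ have modulus at least $|c|$. The same estimates then show that $A_c$ is invertible. So the spectral flow of $(A_c)_{c\in\R}$ is defined, and its absolute value is at most $\sum_c\dim\ker A_c$.

These arguments use only that $u$ is bounded, that $|u|\to1$ uniformly as $|z|\to\infty$, and that $|\nabla u|\lesssim\ang z^{-1}$. We can therefore deform $u$ first through the maps $u(ty,z)$, $t\in[0,1]$, and then through the maps $u(0,z/K)$, with $K$ ranging from $1$ to a large value. Both deformations are continuous in the norm of operators from the domain to $L^2$, so the spectral flow does not change.

For a map independent of $y$, $A_y$ anticommutes with $A_c-A_y$, so only $\ker A_y$ contributes. The spectral flow is thus that of
$$-iD_z+\gamma_0(\lambda-iM_c)\qquad\text{on }L^2(\R^2;\C^3\otimes S_0).$$
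Up to sign, it equals the index of the operator obtained by adding $\de_t$ and letting $c=c(t)$ increase slowly between two large values of opposite signs \cite{RS}. After multiplication by $\gamma_0$, this is the Dirac operator of $\R^3$ with mass term $\Phi=\lambda-iM_c$. For $K$ large, the Callias theorem applies.

The matrix $M_c$ is the cross product with the vector $\pm(\sqrt2Ju,-c)$. The negative eigenbundle of $\Phi$ is therefore the pullback of $TS^2$, or of its conjugate, by the direction of this vector. On a large sphere this direction has degree $\pm d$, so the Chern number is $\pm2d$.
\end{proof}

\section{Zero modes of stable filaments}

We now assume that $u$ is a stable filament of degree $d\ne0$. Consider any sequence $\lambda\to0$ and any nonzero $\Psi=(V,\zeta)\in\ker A_c$, where $c=c(\lambda)$. The symbol $o(1)$ refers to this sequence, and $L:=\log(1/\lambda)$. We fix a radial cutoff $\chi$ on $\R^2$, equal to $1$ on the unit disk and supported in the disk of radius $2$, and set $\chi_R(z):=\chi(z/R)$.

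By \eqref{ext1}, $\Psi$ cannot vanish on $\{|z|\le2R_0\}$. We normalize its $L^2$ norm on this set to be $1$. Applying Lemma \ref{ext} to $(1-\chi_{R_0})\Psi$, we get
\begin{equation}\label{apriori}
\|\ang z^{-1/4}\Psi\|+\|\ang z^{3/4}u\cdot V\|\lesssim1,\qquad\|\Psi\|^2\lesssim L,\qquad\int_{|z|\ge s}|\Psi|^2\lesssim\log\frac2{\lambda s}
\end{equation}
for $1\le s\le1/\lambda$. Let $\psi$ be as in Proposition \ref{identity}, and let $b(y)\in S$ be the mean of $\psi(y,\cdot)$ over $\{|z|\le R_0\}$.

The next lemma is the only place in this section where stability is used.

\begin{lemma}\label{core}
For every fixed $R$,
\begin{equation}\label{core.bd}
\|\Psi-\cS_cb\|_{L^2(\{|z|\le R\})}\le C(R)\lambda\sqrt L,\qquad\|\nabla b\|+\|Bb\|\lesssim\lambda\sqrt L.
\end{equation}
Moreover, $c\to0$, and $\|b\|$ is bounded above and away from zero.
\end{lemma}

\begin{proof}
By \eqref{B.bd} and \eqref{apriori}, $\|\cD_c\Psi\|+\|B\Psi\|\lesssim\lambda\sqrt L$. On $\{|z|\le R\}$, the function $H$ is comparable to $1+c^2$, by Lemma \ref{decay}. Since
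$$\Psi-\cS_cb=(V+Z_c\psi,0)+\cS_c(\psi-b),$$
the first bound follows from \eqref{stab} and the Poincar\'e inequality in $z$. The bound on $\nabla b$ also follows from \eqref{stab}. The bound on $Bb$ holds because $|\psi|\lesssim|\Psi|$ on $\{|z|\le R_0\}$.

The normalization now shows that $(1+c^2)\|b\|$ is bounded above and away from zero. For $|z|\ge R_0$ we have $|\cS_cb|^2\ge\frac12c^2(1+c^2)|b|^2$. Comparing with the first bound in \eqref{apriori} on $\{R_0\le|z|\le R\}$ gives
$$\limsup_{\lambda\to0}\frac{c^2}{1+c^2}\lesssim R^{-3/2}$$
for every large $R$. Hence $c\to0$.
\end{proof}

The derivative $\cJ:=\de_cA_c$ is the self-adjoint operator $\cJ(V,\zeta)=(-i\gamma_0JV,0)$. Its quadratic form is concentrated near the vortex.

\begin{lemma}\label{crossing}
For $l=1,2$, let $\Psi_l=(V_l,\zeta_l)$ and $b_l\in H^1(\R^m;S)$ be sequences with
$$\|\ang z^{-1/4}V_l\|+\|\ang z^{3/4}u\cdot V_l\|+\|b_l\|\lesssim1,\qquad\|\nabla b_l\|=o(1).$$
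Assume that $V_l+Z_0b_l\to0$ in $L^2(\{|z|\le R\})$ for every $R$. Then
$$\ang{\Psi_1,\cJ\Psi_2}=-2\pi d\,\ang{b_1,\Gamma b_2}+o(1).$$
\end{lemma}

\begin{proof}
For $|z|\ge R_0$, decomposing along $u$ and $Ju$ gives
$$|\ang{V_1,\gamma_0JV_2}|\lesssim|u\cdot V_1||V_2|+|V_1||u\cdot V_2|.$$
So the region $\{|z|\ge R\}$ contributes $O(R^{-1/2})$. Since $\de_ku\cdot J\de_lu=-\frac12\omega_{kl}$, the part of the integral weighted by $\chi_R$ equals
$$-\sum_{k<l}\int\chi_R\,\omega_{kl}\ang{b_1,i\gamma_0\gamma_k\gamma_lb_2}+o(1).$$
Write $\omega=dj$ and integrate by parts. Derivatives falling on $b_1$ or $b_2$ give $o(1)$. By \eqref{asym}, those falling on $\chi_R$ give $-2\pi d\ang{b_1,\Gamma b_2}$, up to an error which tends to zero as $R\to\infty$, uniformly in $\lambda$. Let $\lambda\to0$ and then $R\to\infty$.
\end{proof}

By \eqref{apriori} and Lemma \ref{core}, the pair $(\Psi,b)$ satisfies the hypotheses of Lemma \ref{crossing}. We can now identify $b$.

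\begin{proposition}\label{gauss}
We have $\dist_{L^2}(b,\ker A_y)\to0$.
\end{proposition}

\begin{proof}
Take $\beta=\beta(y)$ with $\|\beta\|\lesssim1$ and $\|A_y\beta\|=o(1)$, and set $\Theta:=\chi_{1/\lambda}\cS_0\beta$. By \eqref{osc} and Lemma \ref{decay}, the pair $(\Theta,\beta)$ also satisfies the hypotheses of Lemma \ref{crossing}. Since $A_c=A_0+c\cJ$ and $\ang{\Psi,A_c\Theta}=0$,
\begin{equation}\label{test}
\ang{\Psi,A_0\Theta}=2\pi dc\,\ang{b,\Gamma\beta}+o(|c|).
\end{equation}
Because $\cD_0\cS_0s=0$ for constant $s$,
$$A_0\Theta=\chi_{1/\lambda}\Big(-i\sum_{k\le m}\gamma_k\cS_0\de_k\beta+(B+\lambda\gamma_0)\cS_0\beta\Big)-i(D\chi_{1/\lambda})\cS_0\beta.$$
By \eqref{asym}, $\cS_0s=(-d\,Ju\otimes(D\vartheta)s,\,0)+o(|z|^{-1})|s|$ as $|z|\to\infty$. The matrix $D\vartheta$ anticommutes with $\gamma_0$, and with $\gamma_k$ and $\gamma_k'$ for $1\le k\le m$. Using \eqref{osc}, we deduce that
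\begin{equation}\label{A0}
\big\|A_0\Theta+\chi_{1/\lambda}\cS_0(A_y+\lambda\gamma_0)\beta\big\|\le o(\sqrt L)\,(\|A_y\beta\|+\lambda).
\end{equation}
We also have, for $\beta_1,\beta_2\in L^2(\R^m;S)$,
\begin{equation}\label{norm}
\ang{\cS_0\beta_1,\chi_{1/\lambda}\cS_0\beta_2}=2\pi d^2L\,\ang{\beta_1,\beta_2}+o(L)\|\beta_1\|\|\beta_2\|.
\end{equation}

\emph{Step 1: a bound for $c$.} Take $\beta=\Gamma b$. By \eqref{core.bd}, \eqref{A0} and \eqref{norm}, $\|A_0\Theta\|\lesssim\lambda L$. Then \eqref{test} and \eqref{apriori} give $|c|\lesssim\lambda L^{3/2}$.

\emph{Step 2: $\Psi$ is close to $\cS_0b$.} Let $\rho:=\lambda^{-1}L^{-2}$ and $\Psi':=\Psi-\chi_\rho\cS_cb$. Since $|c|\rho\lesssim1$, the norm of $\cS_c$ is $O(\ang z^{-1})$ for $|z|\le2\rho$. Hence $A_c\Psi'$ is supported in $\{|z|\le2\rho\}$, and
$$|A_c\Psi'|\lesssim\ang z^{-1}\big(|\nabla b|+|Bb|+\rho^{-1}|b|\big).$$
By \eqref{core.bd}, $\|\ang z^{3/4}A_c\Psi'\|\lesssim\rho^{-1/4}$, and $\Psi'$ has norm $O(\lambda\sqrt L)$ on $\{|z|\le2R_0\}$. Applying \eqref{ext1} to $(1-\chi_{R_0})\Psi'$ gives $\|\ang z^{-1/4}\Psi'\|\lesssim\rho^{-1/4}$. So $\Psi'$ is bounded in $L^2(\{|z|\le\rho\})$, and the same is true of $(\cS_c-\cS_0)b$.

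On $\{\rho\le|z|\le2/\lambda\}$, both $\Psi$ and $\cS_0b$ have squared norm $O(\log L)$, by \eqref{apriori} and Lemma \ref{decay}. Therefore
\begin{equation}\label{close}
\|\Psi-\cS_0b\|_{L^2(\{|z|\le2/\lambda\})}=o(\sqrt L).
\end{equation}

\emph{Step 3: the equation for $b$.} Set
$$\tilde c:=\frac{c}{dL},\qquad\sigma:=\lambda+|\tilde c|,\qquad\mathcal A:=A_y+\lambda\gamma_0+\tilde c\,\Gamma.$$
Combining \eqref{test}--\eqref{close}, we find
\begin{equation}\label{eff}
\ang{b,\mathcal A\beta}=o(\sigma)\qquad\text{whenever }\|\beta\|\lesssim1\text{ and }\|A_y\beta\|\lesssim\sigma.
\end{equation}
We have $\mathcal A^2=A_y^2+(\lambda\gamma_0+\tilde c\,\Gamma)^2$, and the eigenvalues of the last term are among $(\lambda\pm\tilde c)^2$. If $|\tilde c|\ge2\lambda$ along a subsequence, then $\beta=\sigma\mathcal A^{-1}b$ is admissible in \eqref{eff}. This gives $\|b\|\to0$, contrary to Lemma \ref{core}. Thus eventually $\sigma\le3\lambda$.

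Let $b^\perp$ be the component of $b$ orthogonal to $\ker A_y$. The space $(\ker A_y)^\perp$ is invariant under $\mathcal A$, and $\mathcal A^2\ge2\lambda^2$ on it. Taking $\beta=\lambda\mathcal A^{-1}b^\perp$ in \eqref{eff} gives $\|b^\perp\|\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Suppose that $u$ is stable and $|d|\ge2$. By Proposition \ref{flow}, for each small $\lambda$ there are three normalized zero modes $\Psi_l\in\ker A_{c_l}$ such that
$$\ang{\Psi_k,\cJ\Psi_l}=0\qquad\text{for }k\ne l.$$
Indeed, if $c_k\ne c_l$ this follows from self-adjointness, since $A_{c_k}-A_{c_l}=(c_k-c_l)\cJ$. Within a single kernel we choose a basis diagonalizing the Hermitian form of $\cJ$.

By Lemma \ref{crossing}, $\ang{b_k,\Gamma b_l}\to0$ for $k\ne l$. By Proposition \ref{gauss}, the $b_l$ approach $\ker A_y$, on which $\Gamma=\pm1$. We thus obtain three asymptotically orthogonal vectors in a two-dimensional space, with norms bounded away from zero. This is a contradiction, so $u$ is unstable.

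Now let $n\ge3$. The translates $u(\cdot+(y,0))$ are precompact in $C^2_{loc}$, and all their limits are filaments of degree $d$, hence unstable. So there is $R_1$ such that $u$ is unstable in every ball $B_{R_1}((y,0))$. Counting disjoint balls of this form in $B_R(0)$ gives the index bound.
\end{proof}

\section{From simple vortices to quantization}

In this section we prove Theorem \ref{main2}. Now $L:=\leps$, $o(1)$ refers to $\eps\to0$, and we omit the subscript $\eps$ from $u$, $f$ and $r$.

If the index is at most $k$, then along a subsequence $u$ is stable in one of any $k+1$ disjoint balls centered on $P$. Rescaling that ball preserves the hypotheses and the values of $\theta$ and $N$. We may therefore assume that $u$ is stable in $B_2$.

\begin{lemma}\label{simple}
If $N\ge2$, then $\inf_{B^m_{3/2}}r/\eps\to\infty$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, two values of $f$ are within $O(\eps)$ of each other at a point of $B^m_{3/2}$. Rescale by $1/\eps$ around one of them. Since $\operatorname{Lip}(f)\to0$, the rescaled graphs converge locally to finitely many planes parallel to $P$, of total multiplicity $d\ge2$. The rescaled solutions converge to a stable entire solution. By (1) and (2), it is a filament of degree $d$. This contradicts Theorem \ref{main1}.
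\end{proof}

Consequently, over $B^m_{3/2}$ the map $f$ splits into Lipschitz functions $f_1,\dots,f_N$ with disjoint graphs, and $u$ has degree one around each of them. Note that $\sup r+\operatorname{Lip}(r)\to0$.

\begin{proposition}\label{separation}
If $N\ge2$, then $\int_{B^m_{1/2}}r^{-2}\,dy\lesssim L^2$.
\end{proposition}

\begin{proof}
Fix $\tau\in C_c^\infty(B_1^m;[0,1])$ with $\tau=1$ on $B^m_{1/2}$, and set
$$\ell(y):=\log\frac{r(y)}\eps+Lr(y)^2\lesssim L,\qquad I:=\int\frac{\tau^2}{r^2\ell}\,dy.$$
It suffices to prove that $I\lesssim L$.

\emph{Step 1: translating one sheet.} Fix $i$, and let
$$\eta:=\eta_0\Big(\frac{|z-f_i(y)|}{r(y)}\Big),\qquad\chi:=\tau\eta,$$
where $\eta_0$ is a cutoff equal to $1$ on $[0,\frac18]$ and to $0$ on $[\frac14,\infty)$. By Lemma \ref{decay}(ii), and because $(\eps/r)^2\ell\to0$ uniformly,
$$\mathcal E:=\int\eps^2h_\eps^2|\nabla\chi|^2\lesssim1+\int\frac{\tau^2\eps^2}{r^4}\,dy\le1+o(1)I.$$

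Let $G$ be the Newtonian kernel, and set $\beta:=d^*(G*(\chi\omega))$. Then $\dive\beta=0$, and $\|d\beta-\chi\omega\|$ is the $\dot H^{-1}$ norm of
$$d(\chi\omega)=d\chi\wedge\tilde\omega+d(d\chi\wedge F).$$
The form $\tilde\omega$ is $O(\eps^{-2})$ and is supported within $O(\eps)$ of the graphs, where $|d\chi|\lesssim1$. So the first term has squared $\dot H^{-1}$ norm $O(L)$. By \eqref{F.bd}, the second has squared norm $O(\mathcal E)$.

Let $\varpi\in C_c^\infty(B_{3/2})$ be equal to $1$ on $B_{5/4}$, and put $\alpha:=\varpi\beta-\chi j$. The identity
\begin{equation}\label{chiomega}
\chi\omega=\chi\tilde\omega-d(\chi F)+d\chi\wedge F
\end{equation}
and Lemma \ref{decay}(ii) show that $\beta$ is bounded on the support of $d\varpi$. Also,
$$d\alpha+d\chi\wedge j=d(\varpi\beta)-\chi\omega,\qquad\dive\alpha+j\cdot\nabla\chi=\nabla\varpi\cdot\beta.$$
We insert this in \eqref{id2}. The third term there is $O(\mathcal E)$, by \eqref{F.bd}. The last term is at most $C\eps^2\|\nabla\alpha\|^2\lesssim L+\mathcal E$, since $|u|\le1+C\eps^2$. By stability each summand on the left of \eqref{id2} is nonnegative. Hence the fields $V_i^e:=\chi\de_eu+\alpha_eJu$ satisfy
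\begin{equation}\label{null}
Q(V_i^e)\lesssim L+o(1)I\qquad\text{for every unit vector }e.
\end{equation}

\emph{Step 2: the effect on the nearest sheet.} Take $y_0$ with $\tau_0\ge L^{1/2}r_0$, where $\tau_0:=\tau(y_0)$ and $r_0:=r(y_0)$. Choose $i\ne k$ with $|f_i(y_0)-f_k(y_0)|=r_0$. Let $X$ be a fixed nonnegative radial bump function, rescaled to the ball of radius $r_0/10$ around $x_0:=(y_0,f_k(y_0))$. We claim that, for small $\eps$, one of the vectors $e=e_n$ and $e=(e_{n-1}+e_n)/\sqrt2$ satisfies
\begin{equation}\label{signal}
|Q(V_i^e,X\de_eu)|\gtrsim\tau_0r_0^{m-2}.
\end{equation}

Near the support of $X$ we have $\chi=0$ and $\varpi=1$, so $V_i^e=\beta_eJu$ with $\beta_e$ harmonic. Thus \eqref{pairing} applies. By \eqref{F.bd} and Lemma \ref{decay}(ii), for $r_0\le s\le4$ we have, with all integrals taken over $B_s(x_0)\cap B_{5/4}$,
$$\int|\tilde\omega|\lesssim s^m,\qquad\int|F|=o(s^{m+1}),\qquad\int_{\{\tau>0\}}|\nabla\eta||F|=o(s^m).$$
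The field $\nabla\beta$ is the convolution of \eqref{chiomega} with a kernel homogeneous of degree $-n$. A dyadic shell of radius $s\ge10r_0$ around $x_0$ therefore contributes $O((\tau_0+s)s^{-2})$ to $\nabla\beta$ on the support of $X$. The shells with $s\ge Kr_0$ contribute $O(\tau_0r_0^{-2}/K)$ in total.

Rescale by $1/r_0$ around $(y_0,f_i(y_0))$, along any sequence of such points $y_0$. Then $\tau/\tau_0\to1$ locally uniformly, and the terms containing $F$ tend to zero. Near each of the two sheets, $\tilde\omega$ converges to a closed form with measure coefficients supported on a plane parallel to $P$. By the constancy theorem and the degree condition, this form is $2\pi$ times the dual form of the plane.

It follows that the rescalings of $r_0^2\tau_0^{-1}\nabla\beta$ converge smoothly to $\nabla^2\vartheta$ near the second plane, which is at distance one from $P$. By \eqref{pairing}, the left side of \eqref{signal}, divided by $\tau_0r_0^{m-2}$, converges along a subsequence to a fixed positive multiple of $|\nabla^2\vartheta(e,e^\perp)|$. Here $e^\perp$ is the rotation of $e$ by $\pi/2$ in the $z$-plane. On $\{|z|=1\}$ the Hessian $\nabla^2\vartheta$ has eigenvalues $\pm1$ in that plane, so this quantity is at least $1/\sqrt2$ for one of the two choices of $e$. This proves \eqref{signal}.

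By Lemma \ref{decay}(ii), we also have
\begin{equation}\label{cost}
Q(X\de_eu)=\int|\nabla X|^2|\de_eu|^2\lesssim r_0^{m-2}\ell(y_0).
\end{equation}

\emph{Step 3: summation.} The set $\{\tau<L^{1/2}r\}$ contributes $O(L)$ to $I$. In its complement, choose points $y_p$ such that the balls $B^m_{r_p/5}(y_p)$ are disjoint and the balls $B^m_{2r_p}(y_p)$ cover the complement. Here $r_p,\tau_p,\ell_p$ are the values of $r,\tau,\ell$ at $y_p$.

There are finitely many choices of $(i,e)$ in Step 2. So there is a subfamily with a common $(i,e)$ for which
$$I\lesssim L+I',\qquad I':=\sum_p\frac{\tau_p^2r_p^{m-2}}{\ell_p},$$
where the sum runs over the subfamily. Let $W:=\sum_p\pm\frac{\tau_p}{\ell_p}X_p\,\de_eu$, with signs chosen to make each pairing with $V_i^e$ positive. By \eqref{signal} and \eqref{cost},
$$Q(V_i^e,W)\gtrsim I',\qquad Q(W)\lesssim I'.$$
Since $Q$ is nonnegative, the Cauchy--Schwarz inequality gives $I'\lesssim Q(V_i^e)$. With \eqref{null}, this yields $I\lesssim L+o(1)I$, and hence $I\lesssim L$.
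\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Lemma \ref{simple} and Proposition \ref{separation} give \eqref{sep}. To compute $\theta$ we use the energy identity of \cite[Propositions 3.1 and 3.4]{PS}, which reads as follows. There are sets of good slices $\mathcal G_\eps\subset B^m_{1/2}$, of measure bounded away from zero. For any $y_\eps\in\mathcal G_\eps$, up to a subsequence, the set $\{|u(y_\eps,\cdot)|<\frac34\}$ is covered by boundedly many disjoint disks of radius $O(\eps)$. If $z_i$ are their centers and $\kappa_i$ the degrees of $u$ on their boundaries, then
$$\theta=\lim_{\eps\to0}\Big(\sum_i\kappa_i^2+2\sum_{i<k}\kappa_i\kappa_k\frac{\lvert\log|z_i-z_k|\rvert}{\leps}\Big).$$

When $N\ge2$, Proposition \ref{separation} allows us to choose $y_\eps\in\mathcal G_\eps$ with $r(y_\eps)\ge L^{-2}$. By (1), every disk lies within $O(\eps)$ of one of the points $f_i(y_\eps)$. By (2), the degrees of the disks near each such point add up to $1$. These disks therefore contribute $1$ in the limit, while pairs of disks near different points contribute $0$. Thus $\theta=N$.
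\end{proof}

\appendix
\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{decay}]
We prove the two upper bounds together. In case (i), let $\eps=1$, $\Sigma=P$ and $L=0$. In case (ii), let $\Sigma=\Sigma_\eps$ and $L=\leps$. Put $t:=\eps+\dist(x,\Sigma)$.

For $0<p<2$, integration over the slices $\{y\}\times\R^2$ shows that the average of $t^{-p}$ on any ball of radius $s$ is $O(s^{-p})$. Similarly, $\tilde\omega$ has mass $O(s^m)$ in such a ball.

Suppose that, for some $a\in(0,2)$,
\begin{equation}\label{boot}\tag{A.1}
h_\eps\lesssim\eps^{-2}(\eps/t)^a+L.
\end{equation}
We show that the same bound holds with $a':=\min\{2,2a\}$ in place of $a$, on a slightly smaller ball in case (ii). Finitely many iterations then give the claim.

Since $\dive j=0$ and $dj=\tilde\omega-dF$,
$$j=d^*G*(\varpi\tilde\omega)-d^*G*d(\varpi F)+O(\sqrt L).$$
In case (ii), $\varpi$ is a cutoff, the formula holds in the interior of $\{\varpi=1\}$, and the error is controlled by $\|j\|_{L^1}$. In case (i), $\varpi=1$. There the estimates below show that the two sides differ by a bounded harmonic field tending to zero as $|z|\to\infty$, which must vanish.

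The first term is $O(1/t)$. The second is a singular integral of $\varpi F$. Let $p:=\min\{\frac32a,\frac32\}$. By \eqref{F.bd} and \eqref{boot},
$$|F|+\eps|\nabla F|\lesssim\eps^{-1}(\eps/t)^p+\eps^2L^{3/2}.$$
We use the gradient bound at distances less than $\eps$, and sum over dyadic shells beyond that. This gives
$$|j|\lesssim t^{-1}+\eps^{-1}(\eps/t)^p\log(2t/\eps)+\sqrt L.$$
On $\{t\ge C\eps\}$ we have $|u|^2\ge\frac12$. By the equation for $h_\eps$ and \eqref{F.bd}, on this set
$$-\eps^2\Delta h_\eps+h_\eps\lesssim|j|^2+\eps^2h_\eps^2+L\lesssim\eps^{-2}(\eps/t)^{a'}+L.$$
The right side changes by at most a bounded factor over distances $\eps$, and by a polynomial factor over larger distances. The Green's function of $1-\eps^2\Delta$ decays exponentially at scale $\eps$. The comparison principle therefore gives \eqref{boot} with exponent $a'$.

We turn to \eqref{asym}. Take any $y_k$ and $s_k\to\infty$, and let $j_k(x):=s_k\,j((y_k,0)+s_kx)$. Then $|j_k|\lesssim|z|^{-1}$ and $\dive j_k=0$. For large $|z|$ we have $|dj|\lesssim|\nabla h||\nabla u|\lesssim|z|^{-3}$, so $dj_k\to0$ locally uniformly off $P$. A subsequence of $j_k$ thus converges to a field $j_\infty$, locally uniformly off $P$ and in $L^1_{loc}(\R^n)$.

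Off $P$, the field $j_\infty$ is closed, with circulation $2\pi d$. Hence $j_\infty-d\,\nabla\vartheta=\nabla\varphi$ for a function $\varphi\in W^{1,1}_{loc}(\R^n)$. This gradient is divergence-free on $\R^n$ and is $O(|z|^{-1})$. So it is harmonic, and it vanishes by the mean value property. This proves the first formula in \eqref{asym}. The second follows because $\nabla u=|u|^{-2}Ju\otimes j+O(|\nabla h|)$ for large $|z|$.

Finally, if $d\ne0$, each slice $\{y\}\times\R^2$ contains a zero of $u$ at bounded distance from $P$. Since $|\nabla h|\lesssim h$, it follows that $\inf_{|z|\le R}h>0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{An} N. Anghel, \emph{On the index of Callias-type operators}, Geom. Funct. Anal. 3 (1993).
\bibitem{Ba} M. Badran, \emph{Stable solutions in the abelian Higgs model}, arXiv:2609.11647.
\bibitem{BGH} M. Badran, M. A. M. Guaraco and A. Halavati, \emph{Integral curvature estimates and geodesic limits for stable abelian Higgs fields}, arXiv:2609.21893.
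\bibitem{BBO} F. Bethuel, H. Brezis and G. Orlandi, \emph{Asymptotics for the Ginzburg--Landau equation in arbitrary dimensions}, J. Funct. Anal. 186 (2001).
\bibitem{Ca} C. Callias, \emph{Axial anomalies and index theorems on open spaces}, Comm. Math. Phys. 62 (1978).
\bibitem{CWYY} H. Chen, J. Wei, H. Yan and W. Yang, \emph{Finite potential energy for entire solutions of the planar Ginzburg--Landau equation}, arXiv:2607.17490.
\bibitem{DDMR} J. D\'avila, M. del Pino, M. Medina and R. Rodiac, \emph{Interacting helical vortex filaments in the three-dimensional Ginzburg--Landau equation}, J. Eur. Math. Soc. 24 (2022).
\bibitem{DS} C. De Lellis and E. Spadaro, \emph{$Q$-valued functions revisited}, Mem. Amer. Math. Soc. 211 (2011).
\bibitem{GL} M. Gromov and H. B. Lawson, \emph{Spin and scalar curvature in the presence of a fundamental group I}, Ann. of Math. 111 (1980).
\bibitem{JR} R. Jackiw and P. Rossi, \emph{Zero modes of the vortex-fermion system}, Nuclear Phys. B 190 (1981).
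\bibitem{LR} F.-H. Lin and T. Rivi\`ere, \emph{Complex Ginzburg--Landau equations in high dimensions and codimension two area minimizing currents}, J. Eur. Math. Soc. 1 (1999).
\bibitem{LYYYZ} X. Lin, D. Yang, S. Yang, W. Yuan and Y. Zhang, \emph{A solution of Problem 2.5 by Brezis on the planar Ginzburg--Landau equation}, arXiv:2609.19020.
\bibitem{LZ} Y. Liu and L. Zhao, \emph{Stable solutions of the Ginzburg--Landau equation}, arXiv:2612.09577.
\bibitem{Mic} M. Micallef, \emph{Stable minimal surfaces in Euclidean space}, J. Differential Geom. 19 (1984).
\bibitem{Mir} P. Mironescu, \emph{Les minimiseurs locaux pour l'\'equation de Ginzburg--Landau sont \`a sym\'etrie radiale}, C. R. Acad. Sci. Paris 323 (1996).
\bibitem{OS} Yu. N. Ovchinnikov and I. M. Sigal, \emph{Ginzburg--Landau equation I. Static vortices}, CRM Proc. Lecture Notes 12 (1997).
\bibitem{PS} A. Pigati and D. Stern, \emph{Quantization and non-quantization of energy for higher-dimensional Ginzburg--Landau vortices}, Ars Inven. Anal. (2023), Paper No. 3.
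\bibitem{RS} J. Robbin and D. Salamon, \emph{The spectral flow and the Maslov index}, Bull. London Math. Soc. 27 (1995).
\bibitem{Sh} I. Shafrir, \emph{Remarks on solutions of $-\Delta u=(1-|u|^2)u$ in $\R^2$}, C. R. Acad. Sci. Paris 318 (1994).
\bibitem{Sm} P. Smyrnelis, \emph{Gradient estimates for semilinear elliptic systems and other related results}, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015).
\bibitem{SW} E. M. Stein and G. Weiss, \emph{Fractional integrals on $n$-dimensional Euclidean space}, J. Math. Mech. 7 (1958).
\bibitem{St} D. Stern, \emph{Existence and limiting behavior of min-max solutions of the Ginzburg--Landau equations on compact manifolds}, J. Differential Geom. 118 (2021).
\bibitem{SZ} P. Sternberg and K. Zumbrun, \emph{Connectivity of phase boundaries in strictly convex domains}, Arch. Ration. Mech. Anal. 141 (1998).
\bibitem{VW} C. Vafa and E. Witten, \emph{Eigenvalue inequalities for fermions in gauge theories}, Comm. Math. Phys. 95 (1984).
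\bibitem{WW} K. Wang and J. Wei, \emph{Second order estimate on transition layers}, Adv. Math. 358 (2019).
\end{thebibliography}

\end{document}
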